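\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\alg}{\mathrm{ALG}}

\title{\bfseries Non-Clairvoyant Weighted Flow Time:\\
$\Theta(\log(1/\eps))$ with Speed $1+\eps$ and $\Theta(\log n)$ at Unit Speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online preemptive scheduling on a single machine to minimize the total weighted flow time when processing times are unknown until completion. With speed $1+\eps$, a competitive ratio of $O(1/\eps)$ has been known for more than twenty years.

Our main result is a randomized algorithm with competitive ratio $O(\log(1/\eps))$, independently of the number of jobs, their weights, and their processing times. This is optimal. To our knowledge, it is an exponential improvement even over algorithms that know all processing times. Without extra speed, the same algorithm is $O(\log n)$-competitive when it is given a polynomial upper bound on the number $n$ of jobs. This matches the classical lower bound for unit weights. Thus, for randomized non-clairvoyant scheduling, arbitrary weights cost only a constant factor. Both bounds are also optimal for gradually revealed jobs with an unrestricted number of operations.
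\end{abstract}

\section{Introduction}

Jobs arrive over time at a single machine that allows preemption. The flow time of a job is the time between its release and its completion, and we want to minimize the weighted sum of flow times. For unit weights and known processing times, running the job with the least remaining work is optimal~\cite{Sch68}. A \emph{non-clairvoyant} algorithm learns a processing time only when the job completes. For $n$ jobs of unit weight, such an algorithm has competitive ratio $\Omega(n^{1/3})$ if it is deterministic and $\Omega(\log n)$ if it is randomized~\cite{MPT94}.

How much does this lack of information really cost? The question has been approached in three ways.
\begin{itemize}
\item \textbf{Partial information.} The algorithm receives estimates at release~\cite{ALT21,ALT22,GKPW26} or during execution~\cite{GKL25,GKL26}. In the model of \emph{gradually revealed jobs} of Lindermayr, Sch\"afer, Schl\"oter, and Stougie~\cite{LSSS26}, a job is a chain of $m$ operations whose lengths become known one at a time, and the ratio $O(m^2)$ is achievable for unit weights. These guarantees deteriorate as the information gets poorer.
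\item \textbf{Extra speed.} On a machine of speed $1+\eps$, there are $O(1/\eps)$-competitive non-clairvoyant algorithms for unit weights~\cite{KP00} and for arbitrary weights~\cite{BD07}. For arbitrary weights, $O(1/\eps)$ is also the best bound we know of with full information~\cite{BLMP06}.
\item \textbf{Randomization.} For unit weights, randomized multilevel feedback~\cite{KP03} is $O(\log n)$-competitive at unit speed~\cite{BL04}.
\end{itemize}
Weights are a serious obstacle. Even with full information, no constant ratio is possible at unit speed, deterministically~\cite{BC09} or with randomization~\cite{Lin26}. We know of no published subpolynomial bound for non-clairvoyant weighted flow time at unit speed; see also the discussion in~\cite{ALT21}.

We determine the randomized competitive ratio of the weighted problem, up to a constant factor, at every speed between $1$ and $3/2$.

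\subsection{Our Results and Techniques}

\begin{theorem}\label{thm:speed}
For every $\eps\in(0,1/2]$, there is a randomized non-clairvoyant algorithm that is $O(\log(1/\eps))$-competitive with speed $1+\eps$ for total weighted flow time on a single machine.
\end{theorem}

The same algorithm, run with a polynomially small parameter $\eps$, needs no extra speed.

\begin{theorem}\label{thm:unit}
For every $N\ge2$, there is a randomized non-clairvoyant algorithm that is $O(\log N)$-competitive at unit speed for total weighted flow time on instances with at most $N$ jobs.
\end{theorem}

The matching lower bound follows from the construction of Motwani, Phillips, and Torng~\cite{MPT94}.

\begin{theorem}\label{thm:lower}
Let $\eps\in[0,1/2]$. With speed $1+\eps$, every randomized non-clairvoyant algorithm has competitive ratio $\Omega(\log\min\{n,1/\eps\})$ on instances with at most $n$ jobs. This holds for unit weights and known $n$, and also for gradually revealed jobs with an unrestricted number of operations.
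\end{theorem}

Hence the optimal ratio is $\Theta(\log\min\{n,1/\eps\})$. The upper bounds use no information about processing times, so they hold in every model of partial information, with weights and for any number of operations or quality of estimates. If processing times are known, our algorithm can be made deterministic. The algorithm does need its parameter, $\eps$ or $N$, and we leave open whether Theorem~\ref{thm:unit} holds without a bound on $n$. We do not optimize constants.

Our starting point is multilevel feedback, with levels that measure elapsed time per unit of weight. We add three ingredients.

\paragraph{Reserves.}
Running a light job while a heavy job waits is risky: the optimum can use that time to finish the heavy job early. We therefore run jobs lighter than $w$ ahead of a job of weight $w$ only while holding back lighter jobs of total weight $\Theta(w\log(1/\eps))$. Such a reserve is large enough to certify that the optimum has active weight $\Omega(w)$. Rules that compare a heavy job with a backlog of denser jobs appear in~\cite{CKZ01,BD07,ALT21}, and unprocessed jobs serve as a counterweight in~\cite{ALT21,GKPW26}. Our reserves form nested bins whose contents change monotonically. This is what limits the harm of holding them back.

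\paragraph{Correlated budgets.}
As in~\cite{KP03,BL04}, a job leaves a level after a random amount of processing, so that it probably has substantial work left. Call this remaining amount a \emph{step}. In those algorithms, every job may receive a logarithmic number of steps. For us this is too much: the optimum may already have finished the reserve, and it could use the time we spend on the reserve to finish a logarithmic factor more weight. We correlate the budgets so that any long run of consecutive jobs receives only $O(1)$ steps per job. The rule remains tractable because its stopping events are contained in the records of independent exponential variables, and such records are independent~\cite{Nev01}.

\paragraph{Discounting.}
A reserve can certify only $O(\log(1/\eps))$ levels at once, but the number of levels is unbounded. We therefore discount the weight of a job by a constant factor every $\Theta(\log(1/\eps))$ levels. The extra speed separates levels that are further apart than this.

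The analysis uses the excess argument of~\cite{GKPW26,LSSS26,GKL26}: for each level, we go back to the last time at which a higher level was served and compare the work released since then with the time available.

\subsection{Organization}

Section~\ref{sec:prelim} reduces both upper bounds to one statement. Section~\ref{sec:queue} treats the budgets in a single queue. Section~\ref{sec:general} presents the algorithm and its analysis. Further related work is in Appendix~\ref{app:related}, and the lower bound is in Appendix~\ref{app:lower}.

\section{Notation and Preliminaries}\label{sec:prelim}

Jobs $1,\dots,n$ are indexed in order of release. Job $j$ has a release date $r_j$, a weight $w_j>0$ revealed at time $r_j$, and a processing time $p_j\ge1$ revealed at its completion time $C_j$. Jobs can be preempted at any time. Job $j$ is \emph{active} at time $\tau$ if $r_j\le\tau<C_j$, and $p_j(\tau)$ is its remaining processing time in the algorithm's schedule. The cost $\sum_jw_j(C_j-r_j)$ equals the integral of the active weight over time.

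We write $\alg$ for the cost of the algorithm and $\opt$ for the optimal cost at unit speed. An algorithm is $c$-competitive if $\EX[\alg]\le c\cdot\opt$ on every instance; the instance does not depend on the random choices. For a set $S$ of jobs, $w(S)$ and $p(S)$ denote its total weight and processing time.

We will use only the following property of the optimum.

\begin{definition}[Cover]
A set $X$ of jobs released by time $\tau$ is an \emph{$\eps$-cover at $\tau$} if, for every $t\le\tau$, the jobs outside $X$ that are released in $[t,\tau]$ have total processing time at most $(1-\eps)(\tau-t)$.
\end{definition}

\begin{theorem}\label{thm:cover}
For every $\eps\in(0,1/2]$, there is a randomized non-clairvoyant algorithm with the following guarantee at unit speed. If $X(\tau)$ is an $\eps$-cover at $\tau$ for every $\tau$, and $X(\cdot)$ is piecewise constant, then
\[
\EX[\alg]\le O(\log(1/\eps))\cdot\Big(\int w(X(\tau))\,d\tau+\sum_jw_jp_j\Big).
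\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
Rescale time so that the algorithm has speed $1$ and the optimum has speed $1/(1+\eps)\le1-\eps/2$. The active jobs of the optimum then form an $(\eps/2)$-cover at every time. Both terms in Theorem~\ref{thm:cover} are at most the cost of the optimum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unit}]
Let $\eps=1/N^2$, and fix an optimal schedule. Let $X(\tau)$ contain a job $j$ released by $\tau$ if $j$ is active in this schedule at $\tau$, or if this schedule completes any job during $(\tau-\eps\opt/w_j,\tau]$. The second condition holds for total time at most $n\eps\opt/w_j$. Hence $\int w(X(\tau))\,d\tau\le(1+\eps n^2)\opt\le2\opt$.

Let $S\ne\emptyset$ be the set of jobs outside $X(\tau)$ released in $[t,\tau]$, and let $x$ be the smallest weight in $S$. Since $\sum_jw_jp_j\le\opt$, we have $p(S)\le\opt/x$. The optimum completes all of $S$ by time $\tau-\eps\opt/x\le\tau-\eps p(S)$. Thus $(1+\eps)p(S)\le\tau-t$. So $X(\tau)$ is an $(\eps/2)$-cover, and Theorem~\ref{thm:cover} applies.
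\end{proof}

It remains to prove Theorem~\ref{thm:cover}. We use the parameters
\[
\Lambda=2^{17},\quad D=\lceil2\log_2(1/\eps)\rceil,\quad Q=2^D,\quad \kappa=4D,\quad \eta=e^{-\kappa/2},\quad \theta=C\kappa,
\]
where $C\ge88$ is an absolute constant chosen in the proof of Lemma~\ref{lem:local}. An $\eps$-cover remains a cover when $\eps$ decreases, so we may assume that $\eps$ is small enough that $\theta\Lambda\le1/\eps$. This gives
\begin{equation}\label{eq:par}
\eps Q\ge\theta\Lambda,\qquad \kappa\ge10,\qquad \eta\le\eps/2,\qquad \Lambda^2e^{-\kappa}\le1/2,\qquad 8Q^4e^{-\kappa}\le1 .
\end{equation}
We round every weight up to a power of $\Lambda$, which loses at most a factor $\Lambda$.

\section{Budgets in a Single Queue}\label{sec:queue}

Consider a queue that serves a sequence of jobs one after another. We measure work in \emph{steps}. Each job gets a budget. It either completes within its budget or \emph{survives} and leaves the queue.

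Split the sequence into \emph{blocks} of $\kappa$ consecutive jobs. For each block, draw independent exponential variables $\xi_0,\dots,\xi_\kappa$ of mean $1$. Let $q_k$ be the unknown remaining work of the $k$th job of the block when it enters the queue. Define $h_0=e^{-\kappa}\xi_0$ and
\[
g_k=e^{-3}h_{k-1},\qquad b_k=\max\{1,\ln(\xi_k/g_k)\},\qquad h_k=\min\{g_ke^{q_k},\xi_k\}.
\]
The block is \emph{defective} if $\sum_{k=0}^\kappa|\ln\xi_k|>6\kappa$.

\begin{quotation}\noindent
\textbf{Budget rule:} In a defective block, every job has budget $1$. In every other block, the $k$th job has budget $b_k$.
\end{quotation}

The rule is non-clairvoyant. If the job completes, then $q_k$ is known. If it survives the budget $b_k$, then $q_k>\ln(\xi_k/g_k)$ and so $h_k=\xi_k$. Informally, long jobs reduce the budgets of their successors, and short jobs increase them.

\begin{lemma}\label{lem:work}
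The jobs of a block receive at most $11\kappa$ steps in total. A block is defective with probability at most $e^{-\kappa}$.
\end{lemma}

\begin{proof}
The first claim is clear for a defective block, so consider another block, with $d\le\kappa$ jobs. Write $\ln^+x=\max\{0,\ln x\}$. Since $\ln(h_k/g_k)=\min\{q_k,\ln(\xi_k/g_k)\}$, job $k$ receives at most
\[
1+\ln^+(h_k/g_k)=1+\ln(h_k/g_k)+\ln^+(g_k/h_k)
\]
steps. If $h_k<g_k$, then $h_k=\xi_k$. As $g_k\le\xi_{k-1}$, the last term is at most $\ln^+\xi_{k-1}+\ln^+(1/\xi_k)$. The middle terms sum to $3d+\ln(h_d/h_0)\le3d+\kappa+\ln^+\xi_d+\ln^+(1/\xi_0)$. The total is therefore at most $4d+\kappa+\sum_{k=0}^d|\ln\xi_k|\le11\kappa$.

For the second claim, $\EX[e^{|\ln\xi_k|/2}]\le\Gamma(1/2)+\Gamma(3/2)<e$. Markov's inequality bounds the probability by $e^{\kappa+1-3\kappa}\le e^{-\kappa}$.
\end{proof}

Call the $k$th job of a block \emph{lucky} if $q_k\ge2$ and $\xi_k\le g_ke^{q_k}/2$. A lucky job survives with at least $\ln2$ steps left, whether or not its block is defective. The next lemma says that, in all suffixes of the sequence simultaneously, the survivors are accounted for by the lucky jobs up to a small error.

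\begin{lemma}\label{lem:suffix}
Fix a sequence of $\nu$ jobs with given remaining work. For $0\le a\le\nu$, let $S(a)$ and $L(a)$ be the numbers of survivors and lucky jobs in positions $a+1,\dots,\nu$. Let
\[
Z=\max_{0\le a\le\nu}\big(S(a)-80L(a)-80\eta(\nu-a)\big)\ \ge0 .
\]
Then $\EX[e^{Z/320}]\le e^4$.
\end{lemma}

\begin{proof}
Call job $k$ of a block a \emph{record} if $\xi_k<g_ke^{q_k}$. In a block that is not defective, every survivor is a record. Let $R_k$ and $L_k$ indicate that job $k$ is a record and that it is lucky. Let $R(a)$ count the records in positions $a+1,\dots,\nu$, and put
\[
\Pi(a)=\EX[R(a)],\qquad \Pi'(a)=\Pi(a)+\eta(\nu-a),\qquad L'(a)=L(a)+\eta(\nu-a).
\]

\emph{Records are independent.} With $A_k=\prod_{i\le k}e^{q_i-3}$, we have $h_k=A_k\min\{h_0,\xi_1/A_1,\dots,\xi_k/A_k\}$. So job $k$ is a record exactly if $\xi_k/A_k$ is smaller than all earlier terms in this minimum. The terms are independent exponential variables. By memorylessness, the minimum of such variables is independent of their relative order. Hence $R_k$ is independent of $(R_1,\dots,R_{k-1})$. Different blocks are independent as well. Consequently,
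\begin{equation}\label{eq:records}
\EX[e^{\lambda R(a)}]\le\exp\big((e^\lambda-1)\Pi(a)\big)\qquad\text{for all real }\lambda .
\end{equation}

\emph{Few survivors.} If $B$ of the at most $\nu-a$ blocks meeting the suffix are defective, then $S(a)\le R(a)+\kappa B$. Cauchy--Schwarz, \eqref{eq:records}, Lemma~\ref{lem:work}, and $\kappa\ge10$ give
\begin{equation}\label{eq:few}
\EX[e^{S(a)/160}]\le\exp\Big(\tfrac12(e^{1/80}-1)\Pi(a)+\tfrac12e^{-79\kappa/80}(\nu-a)\Big)\le e^{\Pi'(a)/150}.
\end{equation}

\emph{Many lucky jobs.} Condition on $\xi_0,\dots,\xi_{k-1}$, and let $x=g_ke^{q_k}$ and $\rho=1-e^{-x/2}$. Since $h_k=\min\{x,\xi_k\}$,
\[
\EX[e^{(R_k+h_k)/8}]=1+\big(\tfrac18+e^{1/8}-1\big)\int_0^xe^{-7y/8}\,dy\le1+0.52\rho .
\]
If $q_k\ge2$, the job is lucky with probability $\rho$. Multiplying by $e^{-L_k}$ then lowers the expectation by at least $(1-1/e)\rho\ge0.52\rho$. If $q_k<2$, then $0.52\rho\le0.26x\le0.26h_{k-1}/e\le h_{k-1}/8$. In both cases,
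\[
\EX\big[e^{(R_k+h_k)/8-L_k}\mid\xi_0,\dots,\xi_{k-1}\big]\le e^{h_{k-1}/8}.
\]
We iterate this within each block. We have $\EX[e^{h_0/8}]\le\exp(e^{-\kappa})$. For the one block that the suffix may enter in the middle, we use $\EX[e^{h_k/8}]\le\EX[e^{\xi_k/8}]=8/7$. Hence $\EX[e^{R(a)/8-L(a)}]\le\frac87\exp(e^{-\kappa}(\nu-a))$. By~\eqref{eq:records}, $\EX[e^{-R(a)/8}]\le e^{-\Pi(a)/9}$. Cauchy--Schwarz now yields
\begin{equation}\label{eq:many}
\EX[e^{-L'(a)/2}]\le1.07\exp\Big(-\tfrac1{18}\Pi(a)-\tfrac12(\eta-e^{-\kappa})(\nu-a)\Big)\le1.07\,e^{-\Pi'(a)/18}.
\end{equation}

\emph{All suffixes.} The functions $S$, $L'$, and $\Pi'$ are non-increasing in $a$. For an integer $z\ge0$, the positions with $\lfloor\Pi'(a)\rfloor=z$ form a deterministic, possibly empty interval $[a',a'']$. On it, $S(a)-80L'(a)\le S(a')-80L'(a'')$. By \eqref{eq:few}, \eqref{eq:many}, and Cauchy--Schwarz,
\[
\EX\big[e^{(S(a')-80L'(a''))/320}\big]\le1.04\,e^{(z+1)/300-z/36}\le1.05\,e^{-z/41}.
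\]
The sum over $z\ge0$ is less than $e^4$.
\end{proof}

\section{Algorithm for General Instances}\label{sec:general}

\subsection{The Algorithm}

The algorithm maintains the following objects.
\begin{itemize}
\item Every active job has an integer \emph{level}. A job of weight $w$ starts at level $-\log_2w$. At level $\ell$, it belongs to the queue $(w,\ell)$, in which one step is $w2^\ell$ time units. Each queue applies the budget rule with its own randomness. A job that survives its budget is \emph{promoted} to level $\ell+1$.
\item The \emph{key} of job $j$ is the pair (level of $j$, $j$). Keys are ordered lexicographically.
\item The \emph{tier} of level $\ell$ is $\lfloor\ell/D\rfloor$. Put $f(\ell)=\Lambda^{-\lfloor\ell/D\rfloor}$. The \emph{discounted weight} of a job of weight $w$ at level $\ell$ is $wf(\ell)$. It is a power of $\Lambda$ and never increases.
\item There is a \emph{bin} $c$ for every integer power $c$ of $\Lambda$.
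\end{itemize}
After every release, completion, or promotion, the algorithm does the following.
\begin{enumerate}
\item Refill the bins from scratch, in increasing order of $c$. The \emph{candidates} for bin $c$ are the active jobs of discounted weight at most $c$ that are not in a lower bin. The bin takes candidates in \emph{decreasing} order of keys until their total discounted weight is at least $\theta c$, in which case it is \emph{full}, or until none remain.
\item Call the highest nonempty bin the \emph{top bin}. Run the job with the smallest key in the top bin.
\end{enumerate}

The events divide time into finitely many half-open \emph{phases}, including one before the first release. If bin $c$ is full, let $\mu_c$ be the smallest level in it. Otherwise, let $\mu_c=-\infty$.

\begin{lemma}\label{lem:bins}
For every bin $c$, the following hold.
\begin{enumerate}
\item[(a)] The bins up to $c$ together have discounted weight at most $2\theta c$.
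\item[(b)] If a job of discounted weight at most $c$ lies in a bin above $c$, then bin $c$ is full and all its jobs have larger keys. In particular, the level of that job is at most $\mu_c$.
\item[(c)] If the top bin in some phase is above $c$, then $\mu_c$ does not decrease from that phase to the next.
\end{enumerate}
\end{lemma}

\begin{proof}
Bin $c$ holds at most $(\theta+1)c$, which gives (a). Part (b) follows from the filling order.

For (c), view a promotion as a deletion followed by an insertion. Only the running job can be deleted. It lies above bin $c$, so its deletion leaves the bins up to $c$ unchanged. Now consider an insertion. Bin $c$ rejects a candidate exactly if the candidates with larger keys have discounted weight at least $\theta c$. So enlarging the candidate set can only enlarge the rejected set. By induction over the bins, no candidate set loses a job. Finally, $\mu_c$ is the largest $\ell$ for which the candidates of level at least $\ell$ have discounted weight at least $\theta c$, and this cannot decrease.
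\end{proof}

\begin{lemma}\label{lem:queues}
\begin{enumerate}
\item[(a)] Each queue serves its jobs one after another, in order of index. The sequence of jobs entering $(w,\ell)$ and their remaining work at entry depend only on the instance and on the randomness of the queues $(w,\ell')$ with $\ell'<\ell$.
\item[(b)] If job $j$ reaches level $\ell$, then $p_j\ge w_j2^{\ell-1}$. Job $j$ receives at most $22\kappa w_j2^\ell$ time units at levels up to $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bins}(b), the running job has the smallest key among the jobs of at least its discounted weight. Jobs of the same weight and smaller key have at least its discounted weight, so there are none. Thus a job runs at level $\ell$ only after all earlier jobs of its weight have completed or passed level $\ell$. This gives (a) by induction on $\ell$.

At the initial level, $w_j2^\ell=1\le p_j$. To reach any later level, a job must survive a budget of at least one step at the level below. The upper bound in (b) follows from Lemma~\ref{lem:work}.
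\end{proof}

\subsection{Local Competitive Analysis}

Fix a time $\tau$, and let $X=X(\tau)$. A tier is \emph{occupied} if it contains the level of a job active at $\tau$. For an occupied tier $s$, let $c_s$ be the highest bin containing such a job, and let $u_s=c_s\Lambda^{s-1}$. By Lemma~\ref{lem:bins}(a), the active weight at $\tau$ is at most
\begin{equation}\label{eq:weight}
2\theta\Lambda\sum_su_s .
\end{equation}
Call $s$ \emph{dominated} if $c_{s'}\ge c_s/\Lambda$ for some occupied tier $s'\ge s+2$. In that case $u_s\le\Lambda^{s+1-s'}u_{s'}$. Since $\sum_{d\ge2}\Lambda^{1-d}\le1/2$, the dominated tiers contribute at most half of $\sum_su_s$.

We charge each undominated tier to one of three sources. The first two are parts of the cover. For $j\in X$, let $s_j$ be the tier of its level at $\tau$, or at its completion if the algorithm has already completed it. Define
\[
V_s=\sum_{j\in X}w_j\Lambda^{-|s_j-s|},\qquad
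A(T)=w\big(\{j\in X: T/Q^2\le\tau-r_j\le TQ^3\}\big).
\]

The third source is bad luck. For a level $i$ above the initial level of weight $w$, consider the sequence of all jobs that are released by time $t$ and ever enter queue $(w,i-1)$. Let $Z_{w,i}(t)$ be the variable $Z$ of Lemma~\ref{lem:suffix} for this sequence. For other $i$, put $Z_{w,i}(t)=0$.

\begin{definition}[Spoiled pair]
Let $u$ be a power of $\Lambda$, let $s$ be an integer, and put $T=uQ^s$. Let $I_s$ be the set of the $3D$ levels in tiers $s-1$, $s$, and $s+1$. The pair $(u,s)$ is \emph{spoiled} at $\tau$ if, for some integer $k\ge0$ and $w=\Lambda^{1-k}u$,
\begin{enumerate}
\item a job of weight $w$ and processing time at least $wQ^{s-1}/2$ is released in $[\tau-TQ^3,\tau]$, and
\item $\sum_{i\in I_s}Z_{w,i}(\tau-T/Q^2)>320(k+4)\kappa$.
\end{enumerate}
Let $H(\tau)$ be the sum of $u$ over all pairs $(u,s)$ that are spoiled at $\tau$.
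\end{definition}

\begin{lemma}\label{lem:spoiled}
We have $\int\EX[H(\tau)]\,d\tau\le\sum_jw_jp_j$.
\end{lemma}

\begin{proof}
Fix $\tau,u,s,k$. By Lemma~\ref{lem:queues}(a), we can apply Lemma~\ref{lem:suffix} one level at a time, conditioning on the lower queues. This gives $\EX[\exp(\sum_{i\in I_s}Z_{w,i}/320)]\le e^{12D}=e^{3\kappa}$. So the second condition has probability at most $e^{-(k+1)\kappa}$.

The first condition is deterministic. Job $j$ can witness it only if $u=\Lambda^{k-1}w_j$ and $Q^{s-1}\le2p_j/w_j$, and then only during an interval of length $uQ^{s+3}$. By~\eqref{eq:par}, the contribution of $j$ is at most
\[
\sum_{k\ge0}(\Lambda^{k-1}w_j)^2e^{-(k+1)\kappa}\sum_{s:\,Q^{s-1}\le2p_j/w_j}Q^{s+3}
\le2w_j^2e^{-\kappa}\cdot\frac{4Q^4p_j}{w_j}\le w_jp_j .\qedhere
\]
\end{proof}

The next lemma is the core of the analysis. It holds for every outcome of the random choices.

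\begin{lemma}\label{lem:local}
If $s$ is occupied and undominated, then $V_s>u_s/\Lambda^4$, or $A(u_sQ^s)>u_s$, or $(u_s,s)$ is spoiled at $\tau$.
\end{lemma}

\subsection{Excess Lemmas}

In this and the next subsection, we fix an occupied undominated tier $s$ and assume for contradiction that none of the three conclusions of Lemma~\ref{lem:local} holds. Write
\[
u=u_s,\qquad \omega=c_s/\Lambda=u\Lambda^{-s},\qquad T=uQ^s,\qquad i_0=(s-1)D-1,\qquad i_1=(s+2)D-1 .
\]
Thus $I_s=\{i_0+1,\dots,i_1\}$. At time $\tau$, the top bin is above $\omega$. Since $s$ is undominated, bin $\omega$ contains no job of level above $i_1$ at that time. Let
\[
K=\{i:\ \max\{i_0,\mu_\omega(\tau)\}\le i\le i_1\}.
\]
A job is \emph{light} at a given time if its discounted weight is at most $\omega$. A light job stays light.

\begin{definition}[Cuts]
A phase is an \emph{$i$-cut} if no job is active, or the top bin is below $\omega$, or the top bin is $\omega$ and the running job has level above $i$. For $i\in K$, let $E_i$ be the last $i$-cut before $\tau$, and let $t_i$ be its end. Let $O_i$ be the set of jobs that are active and have level at most $i$ during $E_i$.
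\end{definition}

The phase containing $\tau$ is not a cut, so $t_i\le\tau$. Also, $t_i\le t_k$ whenever $k\le i$.

\begin{lemma}\label{lem:cut}
Let $i\in K$. During $E_i$, all active jobs are light, and the jobs of $O_i$ lie in bins below $\omega$. Throughout $[t_i,\tau]$, the top bin is at least $\omega$, and every light job that runs has level at most $i$.
\end{lemma}

\begin{proof}
All claims except the last follow directly from the definition of a cut. Suppose that a light job of level above $i$ runs in a phase after $E_i$. That phase is not an $i$-cut, so its top bin is above $\omega$, and $\mu_\omega>i$ by Lemma~\ref{lem:bins}(b). By Lemma~\ref{lem:bins}(c), $\mu_\omega>i$ in the next phase as well. Its top bin is again above $\omega$, since otherwise it would be an $i$-cut. Continuing in this way gives $\mu_\omega(\tau)>i$, contrary to $i\in K$.
\end{proof}

In particular, a job that is released before $t_i$ and runs during $[t_i,\tau]$ belongs to $O_i$. Let $G_i$ be the time spent on $O_i$ during $[t_i,\tau]$. The optimum may be able to use this time for free. The next lemma shows that it amounts, over all cuts together, to only a small fraction of one full bin $\omega$.

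\begin{lemma}[Excess Lemma 1]\label{lem:old}
\begin{enumerate}
\item[(a)] $\sum_{i\in K}f(i)2^{-i}G_i\le264\,\theta\omega/\Lambda$.
\item[(b)] Call a job \emph{old} if it is active at $\tau$ at some level $i\in K$ and was released before $t_i$. At time $\tau$, the old jobs have total discounted weight at most $4\theta\omega/\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $O_i\neq\emptyset$, let $c(i)<\omega$ be the highest bin that contains a job of $O_i$ during $E_i$. Group the indices $i\in K$ by the value $c(i)$. Fix a group with value $c$, and let $k$ be its smallest index. During $E_k$, bin $c$ contains a job of level at most $k$, so $\mu_c\le k$ in that phase.

(a) Let $i$ belong to the group. From $E_i$ on, the jobs of $O_i$ have discounted weight at most $c$. We claim that during $[t_i,\tau]$ they run only at levels up to $k$. After $t_k$, this follows from Lemma~\ref{lem:cut}. During $[t_i,t_k)$, the top bin is at least $\omega>c$. Hence $\mu_c$ is non-decreasing there and is at most $k$. Lemma~\ref{lem:bins}(b) now gives the claim.

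During $E_i$, a job of $O_i$ of weight $w$ has discounted weight at least $wf(i)$. So each of these jobs has weight at most $c/f(i)$, and $w(O_i)\le2\theta c/f(i)$. Let $n_w$ be the number of jobs of weight $w$ in $O_i$. The jobs of $O_i$ that a queue $(w,\ell)$ serves during $[t_i,\tau]$ are consecutive in that queue. Indeed, among all jobs it serves in this interval, they are exactly those released before $t_i$. They therefore meet at most $n_w/\kappa+2$ blocks. By Lemma~\ref{lem:work},
\[
G_i\le\sum_{w\le c/f(i)}\ \sum_{\ell\le k}11(n_w+2\kappa)\,w2^\ell
\le22\cdot2^k\,\frac{(2\theta+4\kappa)c}{f(i)}\le\frac{66\,\theta c\,2^k}{f(i)} .
\]
The group thus contributes at most $66\theta c\sum_{i\ge k}2^{k-i}=132\theta c$. Summing over $c\le\omega/\Lambda$ proves (a).

(b) An old job whose level $i$ is in the group belongs to $O_i$. It is therefore active during $E_k$, with discounted weight at most $c$. During $E_k$, it cannot lie above bin $c$: its level would then be at most $\mu_c\le k$, so it would belong to $O_k$, contrary to $c(k)=c$. By Lemma~\ref{lem:bins}(a), these old jobs have discounted weight at most $2\theta c$ during $E_k$, and hence at $\tau$. Summing over $c\le\omega/\Lambda$ proves (b).
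\end{proof}

Let $Y_i$ be the set of jobs outside $X$ that are released in $[t_i,\tau]$. Let $B_i$ be the time spent on jobs outside $Y_i$ during $[t_i,\tau]$.

\begin{lemma}[Excess Lemma 2]\label{lem:excess}
For every $i\in K$,
\begin{equation}\label{eq:excess}
\sum_{j\in Y_i}p_j(\tau)+\eps(\tau-t_i)\le B_i .
\end{equation}
Moreover,
\begin{equation}\label{eq:credit}
\sum_{i\in K}f(i)2^{-i}B_i\le44\kappa\omega+264\,\theta\omega/\Lambda\le\theta\omega .
\end{equation}
\end{lemma}

\begin{proof}
The machine is busy throughout $[t_i,\tau]$, so it spends $\tau-t_i-B_i$ on $Y_i$. The cover property gives $p(Y_i)\le(1-\eps)(\tau-t_i)$. This proves~\eqref{eq:excess}.

The time $B_i$ is spent on $O_i$ or on $X$. By Lemma~\ref{lem:old}(a), it remains to bound the contribution of $X$ by $44\kappa\omega$. Let $j\in X$ be a job that runs before $\tau$, and let $\ell_j$ be the highest level at which it does so. The tier of $\ell_j$ is $s_j-1$ or $s_j$.

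Suppose that $\ell_j>i$ for some $i\in K$. Then $s_j\ge s-1$, and the discounted weight of $j$ at level $\ell_j$ is at most
\[
w_j\Lambda^{1-s_j}\le\Lambda^{3-s}\,w_j\Lambda^{-|s_j-s|}\le\Lambda^{3-s}V_s\le\omega .
\]
So $j$ is light at that level. By Lemma~\ref{lem:cut}, it runs at that level before $t_i$ and does not run during $[t_i,\tau]$.

Hence $j$ contributes only to indices $i\ge\ell_j$, and it contributes at all only if $s_j\le s+2$. We have $f(i)\le\Lambda^{2-s}$ on $K$. By Lemma~\ref{lem:queues}(b), the contribution of $j$ is at most
\[
\Lambda^{2-s}\cdot22\kappa w_j\sum_{i\ge\max\{\ell_j,i_0\}}2^{\ell_j-i}
\le44\kappa\Lambda^{2-s}w_j\min\{1,Q^{s_j-s+2}\}
\le44\kappa\Lambda^{4-s}w_j\Lambda^{-|s_j-s|}.
\]
The last step uses $Q\ge\Lambda$. The sum over $j$ is at most $44\kappa\Lambda^{4-s}V_s\le44\kappa\omega$.
\end{proof}

\subsection{Bounding a Tier}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
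We derive a contradiction in each of two cases.

\medskip\noindent\textbf{Case 1: $\mu_\omega(\tau)\le i_0$.}
Then $i_0\in K$. Some job $j$ of tier $s$ lies in bin $\Lambda\omega$ at time $\tau$. It is not light, since Lemma~\ref{lem:bins}(b) would otherwise bound its level by $i_0$. So $w_j=\Lambda u$, and $j\notin X$ because $V_s\le u/\Lambda^4$. Since $j$ has never been light, it is not active during $E_{i_0}$. Thus $j\in Y_{i_0}$, and
\[
\tau-t_{i_0}\ge p_j\ge\Lambda uQ^s/2=\Lambda T/2 .
\]
On the other hand, Lemma~\ref{lem:excess} gives $\eps(\tau-t_{i_0})\le\theta\omega2^{i_0}/f(i_0)\le\theta T/Q$. This contradicts $\eps Q\ge\theta\Lambda$.

\medskip\noindent\textbf{Case 2: $\mu_\omega(\tau)>i_0$.}
Now bin $\omega$ is full at $\tau$. Its jobs have levels in $K\subseteq I_s$ and weights at most $\Lambda u$. We show that their total discounted weight is less than $\theta\omega$. Constants hidden in $O(\cdot)$ below may depend on $\Lambda$, but not on $C$.

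For $i\in K$, we have $\Lambda^{-s-1}\le f(i)\le\Lambda^{1-s}$. Lemma~\ref{lem:excess} and~\eqref{eq:par} give
\begin{equation}\label{eq:age}
\tau-t_i\le\frac{\theta\omega2^i}{\eps f(i)}\le\frac{\theta\Lambda TQ^2}{\eps}\le TQ^3 .
\end{equation}
Put $\tau'=\tau-T/Q^2$. We first set aside four kinds of jobs in the bin.
\begin{enumerate}
\item Old jobs contribute at most $4\theta\omega/\Lambda$, by Lemma~\ref{lem:old}(b).
\item Jobs in $X$ have total weight at most $\Lambda V_s\le u$, so they contribute $O(\omega)$.
\item Jobs outside $X$ released after $\tau'$ have total processing time at most $T/Q^2$, by the cover property. Each has $p_j\ge w_jQ^{s-1}/2$. So their total weight is at most $2u/Q$, and they contribute $O(\omega)$.
\item Each queue contains at most one job that has already run at its current level. These jobs contribute at most $3D\Lambda^{1-s}\sum_{w\le\Lambda u}w=O(\kappa\omega)$.
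\end{enumerate}

For $i\in K$ and $w\le\Lambda u$, let $U_{w,i}$ be the set of jobs of weight $w$ that are released in $[t_i,\tau']$, reach level $i$ at some time, and do not run at level $i$ before $\tau$. This includes jobs that reach level $i$ only after $\tau$. Every job of the bin that we have not set aside belongs to the set $U_{w,i}$ for its weight and level.

Consider a nonempty set $U_{w,i}$, and suppose first that $i$ is not the initial level of weight $w$. By Lemma~\ref{lem:queues}(a), $U_{w,i}$ consists of all survivors in a suffix of the sequence that defines $Z_{w,i}(\tau')$. Start this suffix at the first job of $U_{w,i}$. Let $M_{w,i}$ be its length and $L_{w,i}$ the number of its lucky jobs. Then
\begin{equation}\label{eq:U}
|U_{w,i}|\le80(L_{w,i}+\eta M_{w,i})+Z_{w,i}(\tau').
\end{equation}
Each lucky job in the suffix has $p_j(\tau)\ge(\ln2)w2^{i-1}\ge w2^i/3$. Each job in the suffix has $p_j\ge w2^{i-2}$. If instead $i$ is the initial level, every job of $U_{w,i}$ has $p_j(\tau)=p_j\ge w2^i$. We then count all these jobs as lucky and put $M_{w,i}=0$, so that~\eqref{eq:U} holds again. For empty $U_{w,i}$, put $L_{w,i}=M_{w,i}=0$.

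All jobs counted here are released in $[t_i,\tau']$. Those in $X$ have total weight at most $A(T)\le u$, by~\eqref{eq:age}. The others belong to $Y_i$, and $p(Y_i)\le\tau-t_i$. Using $4\eta\le3\eps$ and~\eqref{eq:excess}, we obtain for each $i\in K$
\[
\sum_ww(L_{w,i}+\eta M_{w,i})
\le2u+2^{-i}\Big(3\sum_{j\in Y_i}p_j(\tau)+4\eta(\tau-t_i)\Big)
\le2u+3\cdot2^{-i}B_i .
\]

It remains to bound the terms $Z_{w,i}(\tau')$. Let $w=\Lambda^{1-k}u$, and suppose that some $U_{w,i}$ is nonempty. By~\eqref{eq:age} and Lemma~\ref{lem:queues}(b), any of its jobs witnesses the first condition for a spoiled pair. Since $(u,s)$ is not spoiled, $\sum_{i\in I_s}Z_{w,i}(\tau')\le320(k+4)\kappa$. After discounting, these terms total at most
\[
\sum_{k\ge0}\Lambda^{1-s}\cdot\Lambda^{1-k}u\cdot320(k+4)\kappa=O(\kappa\omega).
\]

Multiply~\eqref{eq:U} by $wf(i)$, sum over all nonempty sets, and add the jobs that we set aside. By~\eqref{eq:credit}, the discounted weight of bin $\omega$ is at most
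\[
\frac{4\theta\omega}{\Lambda}+240\sum_{i\in K}f(i)2^{-i}B_i+O(\kappa\omega)
\le\frac{63364}{\Lambda}\,\theta\omega+O(\kappa\omega)
\le\frac{\theta\omega}{2}+O(\kappa\omega).
\]
For a sufficiently large absolute constant $C=\theta/\kappa$, this is less than $\theta\omega$. So the bin is not full, a contradiction.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Fix $\tau$. We sum $u_s$ over the undominated tiers, according to the three cases of Lemma~\ref{lem:local}.

Since $\sum_sV_s\le2w(X)$, the tiers with $V_s>u_s/\Lambda^4$ contribute at most $2\Lambda^4w(X)$.

Group the tiers with $A(u_sQ^s)>u_s$ by $b=\lfloor\log_Q(u_sQ^s)\rfloor$. Let $A_b$ be the weight of the jobs $j\in X$ with $Q^{b-2}\le\tau-r_j<Q^{b+4}$. Then $\sum_bA_b\le6w(X)$. Every tier $s$ in group $b$ satisfies $u_s<A_b$ and $Q^{b-s}\le u_s<Q^{b-s+1}$. These ranges are disjoint for different $s$, so the group contributes at most $A_b(2+Q^{-1}+Q^{-2}+\cdots)\le4A_b$. All groups together contribute at most $24w(X)$.

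The tiers for which $(u_s,s)$ is spoiled contribute at most $H(\tau)$.

The undominated tiers account for at least half of $\sum_su_s$. By~\eqref{eq:weight}, the active weight at $\tau$ is therefore $O(\theta)\cdot(w(X(\tau))+H(\tau))$. We integrate over $\tau$, take expectations, and apply Lemma~\ref{lem:spoiled}. Since $\theta=O(\log(1/\eps))$, the theorem follows.
\end{proof}

\paragraph{Known processing times.}
If processing times are known, replace the budget rule by the following one: complete the job if it has less than two steps left, and otherwise give it one step. A block then receives at most $2\kappa$ steps. Every survivor has received one step and has at least one step left. We can thus call all survivors lucky, which makes $Z=0$. The analysis uses nothing else about the budgets, so Theorems~\ref{thm:speed} and~\ref{thm:unit} hold for a deterministic clairvoyant algorithm.

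\appendix

\section{Further Related Work}\label{app:related}

Let $W$, $P$, and $\Delta$ be the ratios between the largest and smallest weights, processing times, and densities. With full information and unit speed, Azar and Touitou~\cite{AT18} achieve $O(\log\min\{W,P,\Delta\})$, building on~\cite{CKZ01,BD07}. With estimates of distortion $\mu$, Azar, Leonardi, and Touitou~\cite{ALT21} achieve $O(\mu^2\log W)$ and $O(\mu^3\log(\mu\min\{P,\Delta\}))$. Our bounds involve none of these parameters.

Theorem~\ref{thm:unit} does not extend to parallel machines. Already on two machines, weighted flow time has polynomial lower bounds for randomized clairvoyant algorithms~\cite{CKZ01}.

A logarithmic dependence on spare capacity is known in a stochastic setting. Bansal, Kamphorst, and Zwart~\cite{BKZ18} show that a variant of randomized multilevel feedback is within $O(\log\frac1{1-\rho})$ of the optimal unweighted mean flow time in a GI/GI/1 queue of load $\rho$, under moment assumptions. Theorem~\ref{thm:speed} gives an analogous bound for adversarial instances with weights.

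\section{Lower Bounds}\label{app:lower}

We include the argument of~\cite{MPT94}, in the discrete form used in~\cite{ALT22,LSSS26}, to confirm that it applies in our model.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
First let $\eps=0$. Let $b$ be large, $k=16^b$, and $t=2k-4k^{3/4}$. At time $0$, release $k$ jobs with independent processing times, where $\Pr[p_j=x]=2^{-x}$ for integers $x\ge1$. At each of the times $t,\dots,t+k^2-1$, release a unit job. All weights are $1$. Splitting every job into unit operations reveals nothing, so the argument also covers gradually revealed jobs.

By Chebyshev's inequality, with probability $1-O(k^{-1/2})$ the first $k$ jobs have total size at most $2k+k^{3/4}$, and at least $k^{3/4}/2$ of them have size above $b$. An offline schedule can then finish all but $\lceil5k^{3/4}/b\rceil$ of them by time $t$. It runs every unit job on release and finishes the remaining jobs at the end. Hence $\EX[\opt]=O(k^{11/4}/b)$.

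Fix a deterministic algorithm. Whenever the elapsed time of one of the first $k$ jobs reaches a positive integer, the job completes with probability $1/2$, independently of the past. There are at most $t$ such moments by time $t$. So, with probability $1-O(k^{-1/2})$, at least $k^{3/4}$ of these jobs are unfinished at $t$. Given the history, each of them has at least one unit left with probability at least $1/2$. The number $F$ of jobs for which this happens thus has expectation $\Omega(k^{3/4})$. From time $t$ on, completing $x$ of these jobs or of the unit jobs takes at least $x$ time units. Hence at least $F$ jobs are active throughout $[t,t+k^2)$, and $\EX[\alg]=\Omega(k^{11/4})$. By Yao's principle, the ratio is $\Omega(b)$. Taking the largest $b$ with $k+k^2\le n$ gives $\Omega(\log n)$.

Now suppose that an algorithm is $c$-competitive with speed $1+\eps$. Consider unit-weight instances with at most $\min\{n,1/\eps\}$ jobs. A unit-speed machine can simulate this algorithm on the processing times $(1+\eps)p_j$. Inserting the additional work into an optimal schedule delays each job by at most $\eps\sum_jp_j\le\eps\opt$, so the optimum at most doubles. The simulation is therefore $2c$-competitive at unit speed, and the first part gives $c=\Omega(\log\min\{n,1/\eps\})$.
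\end{proof}

\end{document}
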